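\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\mom}{\langle\cdot\rangle}
\newcommand{\tP}{\tilde\Phi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Einstein-Vlasov system]{Global regularity and geodesic completeness for the Einstein-Vlasov system with $U(1)\times\mathbb{R}$ isometry group}
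\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 3+1 dimensional Einstein-Vlasov system with a $U(1)\times\R$ isometry group. For smooth asymptotically conical Cauchy data of arbitrary size, we prove that no singularity forms, on the axis or elsewhere, and that the maximal development is causally geodesically complete. In particular it has no continuous extension. The gravitational field may carry both polarizations, the matter may rotate, and particles may cross the axis. The main step is a power law bound for the energy contained in a thin cylinder around the axis.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction and previous results}
Consider a 3+1 dimensional spacetime $({}^{(4)}M,{}^{(4)}g)$ and a function $f\ge0$ on the bundle $\mathcal P$ of future directed unit timelike vectors. The Einstein-Vlasov system is
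\begin{equation}\label{EV}
\begin{cases}
{}^{(4)}G_{\mu\nu}=\int_{\mathcal P_x}p_\mu p_\nu f\,d\mathrm{vol}_{\mathcal P_x},\\
f\text{ is constant along the geodesic flow.}
\end{cases}
\end{equation}
It describes a self-gravitating gas of particles of unit mass which do not collide.

The collapse of an infinite cylinder is a classical test of Penrose's cosmic censorship conjectures. An asymptotically flat cylindrical spacetime has no trapped cylinders and no compact trapped surfaces \cite{BCM}, so one does not expect a horizon to hide a singularity. Cylinders of dust do collapse to singular lines, and this is one origin of Thorne's hoop conjecture \cite{Th2}. Apostolatos and Thorne \cite{AT} found that any amount of counter-rotation halts the collapse of a thin shell. The numerical work on long spindles of collisionless matter \cite{ST,East} concerns a related question. The mathematical problem is whether a smooth collisionless cylinder, interacting with its own gravitational waves, can become singular.

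In the vacuum and electrovacuum cases, Berger, Chru\'sciel and Moncrief \cite{BCM} proved global existence and causal geodesic completeness. There the equations reduce to a radial wave map on 2+1 dimensional Minkowski space, to which the theorems of Christodoulou and Tahvildar-Zadeh \cite{CT1,CT2} apply; see also Struwe \cite{Struwe}. With massive matter the wave map no longer decouples from the metric. Andersson, Gudapati and Szeftel \cite{AGS} proved global regularity for a coupled system of this kind, the equivariant Einstein-wave map system. Chen and Zhou \cite{CZ1,CZ2} then treated the Einstein-Klein-Gordon system with $U(1)\times\R$ symmetry, for polarized metrics and under sign conditions on the data. They did not address completeness.

For \eqref{EV}, the large data results known to us in these symmetry classes avoid the fixed points of the group. Andr\'easson \cite{An} obtained global foliations in Gowdy symmetry, where there is no axis. In spherical symmetry small solutions are complete \cite{RR}, and for large solutions a first singularity must lie at the centre \cite{RRS}. The closest work to ours is that of Fj\"allborg \cite{Fj}, who showed that a first singularity of a cylindrical solution must lie on the axis. His global existence theorems assume that $f$ vanishes in a fixed neighbourhood of the axis throughout the evolution. In the unpolarized case they also assume bounds on all derivatives of the wave variables there.

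In this paper we show that the axis stays regular, without any assumption on the evolution, and that the spacetime is causally geodesically complete.

\subsection{Spacetimes with $U(1)\times\R$ isometry group}
Let the group act on $\R^3=\R^2_x\times\R_z$ by rotations of $x=(r\cos\theta,r\sin\theta)$ and translations of $z$. We assume no discrete symmetry, and write
\begin{equation}\label{metric}
{}^{(4)}g=e^{-2\gamma}g+e^{2\gamma}(dz+A)^2,\qquad
g=-e^{2\alpha}dt^2+e^{2\beta}dr^2+r^2(d\theta+w\,dt)^2 .
\end{equation}
The functions $\alpha,\beta,\gamma,w$ and the 1-form $A$ are smooth in $(t,x)$ and rotation invariant. We have $\alpha=\beta=0$ on the axis and $w\to0$ as $r\to\infty$. The function $r^2$ is the Gram determinant of $\pa_\theta,\pa_z$, and $\beta$ is Thorne's C-energy \cite{Th1} up to a factor. The two polarizations of the gravitational field are described by the complex 1-form
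\[
\Psi=d\gamma+ib,\qquad b=\tfrac12e^{2\gamma}*_g dA .
\]
It vanishes exactly where ${}^{(4)}\nabla\pa_z=0$.

\subsection{The Cauchy data}
As in \cite{Fj,CZ1}, the data are given on a slice orthogonal to the hypersurfaces $r=\text{const}$. On such a slice, $\beta$ and $\Psi$ are determined by the two fundamental forms.

\begin{deff}\label{data}
A smooth $U(1)\times\R$ invariant solution of the Einstein-Vlasov constraint equations on $\R^3$ is called admissible if:
\begin{enumerate}
\item[(i)] the Gram determinant of $\pa_\theta,\pa_z$ equals $|x|^2$, and its normal derivative vanishes;
\item[(ii)] $f$ and $\Psi$ have compact support modulo translations in $z$;
\item[(iii)] $\beta$ is bounded.
\end{enumerate}
\end{deff}

The constraints are ordinary differential equations in $r$, see \eqref{Ein} and \eqref{twist} below. They show that $\beta$ increases to a limit $\beta_\infty$, so the end is a cone of angle $2\pi e^{-\beta_\infty}$. Thus (iii) is the condition of asymptotic flatness in this symmetry class, and $\beta_\infty$ may be arbitrarily large. Condition (ii) implies that the total momentum along the axis vanishes. The total angular momentum is not required to vanish. The data of \cite{Fj} are the admissible data for which the group action is orthogonally transitive.

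\subsection{The global Cauchy problem}
The local theory is due to Choquet-Bruhat \cite{CB}; see \cite{Ri} for the maximal development.

\begin{theorem}\label{local}
Smooth Einstein-Vlasov data, with momentum support compact over compact sets, have a unique maximal globally hyperbolic development. Symmetries of the data extend to it.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
The maximal development of any admissible data set is $\R\times\R^3$, with a smooth metric of the form \eqref{metric} and a smooth $f$. It is future and past causally geodesically complete. Moreover, there is $\delta>0$ such that for every $\eps>0$,
\[
\beta(t,r)\le C_\eps(1+|t|)^\eps r^\delta,\qquad |\gamma(t,r)|\le C\sqrt{\log(2+|t|)},
\]
and on the support of $f$ the energy of a particle relative to the slices is at most $C_\eps(1+|t|)^\eps$.
\end{theorem}

Galloway, Ling and Sbierski \cite{GLS} proved that a smooth, globally hyperbolic, timelike geodesically complete spacetime has no extension with continuous metric. We therefore obtain strong cosmic censorship in this class, with no genericity assumption.

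\begin{corr}
The maximal development of any admissible data set is $C^0$-inextendible.
\end{corr}

The proof starts from the null coordinates of \cite{AGS,CZ1}, and then has three main ingredients. First, the curvature of the orbit space has a sign, up to a null form in $\Psi$. The Gauss-Bonnet formula therefore controls the blueshift of a fast particle in terms of the energy alone. This excludes very energetic particles falling almost radially towards the axis. Second, we make the non-concentration argument for radial wave maps \cite{CT1,Struwe} quantitative, and close it by a weighted version of Widman's hole-filling method \cite{Wi}. This gives the bound on $\beta$ directly, so no small energy theory is needed. Third, we use the idea of Glassey and Strauss \cite{GS} that matter travels more slowly than light. It bounds the curvature by $\log^2\|\pa f\|_{L^\infty}$ up to the axis. The square is acceptable because the Jacobi equation is of second order.

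The paper is organized as follows. Section 2 contains the reduction to 2+1 dimensions, and Section 3 the energy estimates and null coordinates. In Section 4 we study fast particles. In Section 5 we prove the bound on $\beta$, and in Section 6 the bound on the momenta. Section 7 gives the pointwise estimates up to the axis. In Section 8 we finish the proof of Theorem \ref{main}.

Implicit constants in $\lesssim$ and $\approx$ depend only on the data unless we say otherwise. The letter $c$ in an identity stands for numerical constants whose values play no role.

\section{Reduction to a 2+1 dimensional system}
\subsection{The field equations}
We use the $g$-orthonormal frame
\[
e_0=e^{-\alpha}(\pa_t-w\pa_\theta),\qquad e_1=e^{-\beta}\pa_r,\qquad e_2=r^{-1}\pa_\theta,
\]
with dual frame $\vartheta^a$. Put $e_\pm=e_0\pm e_1$ and $\Psi_\pm=\Psi(e_\pm)$. Note that $\Psi_2=ib_2$.

Write the momentum covector of a particle of mass $m_0\in\{0,1\}$ as $\xi+q(dz+A)$, with $\xi$ a covector in the variables $(t,x)$. With $\xi_\pm=\xi^0\pm\xi^1$, the mass shell relation is
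\[
\xi_+\xi_-=M^2:=\mu^2+(\xi^2)^2,\qquad \mu^2=m_0^2e^{-2\gamma}+q^2e^{-4\gamma}.
\]
For the matter $m_0=1$, and we set
\[
d\nu=f\,\frac{d\xi^1d\xi^2dq}{\xi^0},\quad \varrho=\int(\xi^0)^2d\nu,\quad j_a=\int q\xi_a\,d\nu,\quad
\sigma=\int(e^{-2\gamma}+2q^2e^{-4\gamma})\,d\nu .
\]
The standard Kaluza-Klein reduction along $\pa_z$ (see \cite{Mo,CBbook}) turns the Einstein equations into
\begin{equation}\label{KK}
\begin{gathered}
G_{ab}(g)=T_{ab}:=2\Re\Psi_a\bar\Psi_b-g_{ab}\Psi^d\bar\Psi_d+\int\xi_a\xi_b\,d\nu,\\
D^a\Psi_a=-\tfrac12\sigma,\qquad d(e^{2\gamma}b)=c*j,\qquad\text{where } D=\nabla-2ib .
\end{gathered}
\end{equation}
The last equation is equivalent to $D\wedge\Psi=ice^{-2\gamma}*j$.

Let $\kappa=\frac12re^{-\alpha-\beta}w_r$, and define
\begin{align*}
\bfe&=T_{00}+\kappa^2=|\Psi_0|^2+|\Psi_1|^2+b_2^2+\kappa^2+\varrho,\\
\bfp&=T_{11}-\kappa^2=|\Psi_0|^2+|\Psi_1|^2-b_2^2-\kappa^2+\textstyle\int(\xi^1)^2d\nu,\\
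\bfm&=T_{01}=2\Re\Psi_0\bar\Psi_1-\textstyle\int\xi^0\xi^1d\nu,\\
\bfk&=T_{22}+3\kappa^2=|\Psi_0|^2-|\Psi_1|^2+b_2^2+3\kappa^2+\textstyle\int(\xi^2)^2d\nu .
\end{align*}
These quantities satisfy
\begin{equation}\label{ineq}
\bfe\pm\bfm\ge|\Psi_\pm|^2+\tfrac12(\bfe-\bfp),\quad |\bfp\pm\bfm|\le\bfe\pm\bfm,\quad|\bfp|\le\bfe,\quad \bfk\ge-|\Psi_+||\Psi_-| .
\end{equation}
The orbit space has the metric $\check g=-e^{2\alpha}dt^2+e^{2\beta}dr^2$, with connection form $\omega=e^{\alpha-\beta}\alpha_rdt+e^{\beta-\alpha}\beta_tdr$. The components $00$, $01$, $11$ and $22$ of $G=T$ read
\begin{gather}
\beta_r=re^{2\beta}\bfe,\qquad\beta_t=re^{\alpha+\beta}\bfm,\qquad\alpha_r=re^{2\beta}\bfp,\label{Ein}\\
\omega=re^\beta(\bfp\,\vartheta^0+\bfm\,\vartheta^1),\qquad d\omega=-\bfk\,\vartheta^0\wedge\vartheta^1.\label{GB}
\end{gather}
The components $02$ and $12$ of $G=T$ and of the equation for $b$ read
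\begin{equation}\label{twist}
d(r^2\kappa)=cr^2(T_{02}\vartheta^1+T_{12}\vartheta^0),\qquad
d(re^{2\gamma}b_2)=cr(j_0\vartheta^1+j_1\vartheta^0).
\end{equation}

\subsection{The geodesic equations}
Along a causal geodesic of ${}^{(4)}g$ the quantities
\[
q,\qquad L=r\xi^2+qA(\pa_\theta)
\]
are constant. If $\tau$ is the affine parameter, let $ds=e^{2\gamma}d\tau$, and denote $d/ds$ by a dot. The projected curve has tangent $\xi$ and satisfies
\[
\nabla_\xi\xi_a=q\,(dA)_{ab}\xi^b+(m_0^2e^{-2\gamma}+2q^2e^{-4\gamma})\pa_a\gamma .
\]
In our frame this gives
\begin{equation}\label{geo}
\begin{aligned}
\dot\xi_\pm&=\mp\omega(\xi)\xi_\pm\pm e^{-\beta}\frac{(\xi^2)^2}{r}+O\big(M(|\kappa|+|b_2|)\xi_\pm+M^2|\Psi_\mp|\big),\\
\dot\xi^2&=-e^{-\beta}\frac{\xi^1\xi^2}{r}+O\big(\mu(\xi_+|\Psi_+|+\xi_-|\Psi_-|)\big),\\
\dot t&=e^{-\alpha}\xi^0,\qquad\dot r=e^{-\beta}\xi^1,\qquad\dot\theta=\xi^2/r-we^{-\alpha}\xi^0 .
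\end{aligned}
\end{equation}

\subsection{Existence of the gauge}
Let $f$ and $\Psi$ vanish initially for $r\ge r_0$. By uniqueness, the development of this part of the data is the flat solution
\begin{equation}\label{ext}
f=\Psi=0,\qquad r^2\kappa=\text{const},\qquad e^{-2\beta}=e^{-2\beta_\infty}+r^2\kappa^2,\qquad(\alpha+\beta)_r=0 .
\end{equation}

\begin{lemma}\label{gauge}
The development of admissible data contains a slab $\{|t|<t_1\}\times\R^3$, with $t_1>0$, on which the metric has the form \eqref{metric}.
\end{lemma}
\begin{proof}
Let $t$ be the $g$-proper time on the axis, and extend it to be constant along the gradient lines of $r$. By (i), the initial slice is $\{t=0\}$. By \eqref{ext} and compactness, the level sets with small $|t|$ reach infinity and fill a slab.

To check smoothness at the axis, apply the equivariant Morse lemma to $r^2$. It gives coordinates $(\tau,x)$ with $r=|x|$, in which smooth invariant functions are smooth and even in $r$. On the orbit space $\nabla r$ is a multiple of $\pa_r+h\pa_\tau$ with $h$ odd, so $t$ is even. Adding an even function to $\theta$ removes the term $dr\,d\theta$, and adding a function of $t$ gives $w\to0$ at infinity.
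\end{proof}

From now on $[0,t_*)$ is the maximal interval on which the development exists in the gauge \eqref{metric}. By time reversal it suffices to consider $t\ge0$.

\section{Energy estimates and null coordinates}
\subsection{Estimates on the slices}
We write $\Theta$ for any nonnegative function such that, for every $\eps>0$,
\[
\Theta\le C_\eps\Big(1+\frac{1+t}r\Big)^\eps .
\]

\begin{proposition}\label{energy}
The solution is given by \eqref{ext} for $r\ge r_0+t$. Everywhere we have
\[
|\alpha|\le\beta\le\beta_\infty,\qquad\int_0^r\bfe\,r'dr'\le\beta,\qquad|b_2|+|\kappa|\lesssim\frac\beta r,
\]
\begin{equation}\label{gam}
|\gamma(t,r)-\gamma(t,r')|\lesssim|\log(r/r')|^{1/2},\qquad e^{|\gamma|}\le\Theta .
\end{equation}
Along every causal geodesic,
\begin{equation}\label{L}
\xi^2=L/r+O(\mu).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{Ein}, $|\alpha_r|\le\beta_r$. Hence $|\alpha|\le\beta$, and $|dr/dt|\le1$ on causal curves. This gives the first assertion, and with it the bounds on $\beta$ and $\int\bfe\,r'dr'$. By \eqref{twist}, $|\pa_r(r^2\kappa)|\lesssim r^2\bfe$ and $|\pa_r(rb_2)|\lesssim r\bfe$, which bounds $\kappa$ and $b_2$.

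The Cauchy-Schwarz inequality gives \eqref{gam}, since $\gamma$ is constant for $r\ge r_0+t$. Finally $|\pa_rA(\pa_\theta)|\lesssim re^{-2\gamma}|b_0|$, and $e^{-4\gamma(t,r')}\lesssim e^{-4\gamma(t,r)}r/r'$ for $r'\le r$. Thus $|A(\pa_\theta)|\lesssim re^{-2\gamma}$, which is \eqref{L}.
\end{proof}

The functions $f$, $q$ and $L$ are bounded on the support of $f$. This makes the sources in the equations for $\Psi$ subcritical. Put
\[
\bfs=\sigma+e^{-2\gamma}|j_2|+b_2^2+|\kappa b_2|.
\]

\begin{lemma}\label{source}
We have $\bfs\lesssim\bfe-\bfp$ and $|j|\lesssim\varrho^{2/3}$. For $r\le1$,
\[
e^{2\gamma}|b_2|\lesssim r^{-1/3},\qquad\bfs\le\Theta(\varrho^{2/3}+r^{-4/3}),\qquad r\bfs\le\Theta(\varrho^{1/3}+r^{-1/3}).
\]
\end{lemma}
\begin{proof}
The first bound follows from $\bfe-\bfp=2b_2^2+2\kappa^2+\int M^2d\nu$. Splitting the integrals at $|(\xi^1,\xi^2)|=\varrho^{1/3}$, we get
\[
\int d\nu\lesssim\varrho^{1/3},\qquad\int\xi^0d\nu\lesssim\varrho^{2/3}.
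\]
Hence $|j|\lesssim\varrho^{2/3}$ and $\sigma\le\Theta\min(\varrho^{1/3},\varrho^{2/3})$. By \eqref{L}, also $r|j_2|\le\Theta\varrho^{1/3}$. By \eqref{twist} and H\"older's inequality, $re^{2\gamma}|b_2|\lesssim\int_0^r\varrho^{2/3}r'dr'\lesssim r^{2/3}$. The remaining terms of $\bfs$ are $O(|b_2|/r)$.
\end{proof}

\subsection{Null coordinates}
Following \cite{CZ1}, let $u,v$ solve $e_+u=e_-v=0$, with $v=-u=r$ at $t=0$ and $u=v$ on the axis. They are smooth up to the axis, as one sees by extending $\alpha,\beta$ evenly in $r$. Put
\[
T=\frac{v+u}2,\qquad R=\frac{v-u}2,\qquad\pa_\pm=\pa_T\pm\pa_R .
\]
On the orbit space we define $\mathcal F,\mathcal G,\lambda$ by
\[
\pa_+=e^{\mathcal F}e_+,\qquad\pa_-=e^{\mathcal G}e_-,\qquad2\lambda=\mathcal F+\mathcal G .
\]
Then $\check g=-e^{2\lambda}du\,dv$, $r_+:=\pa_+r=e^{\mathcal F-\beta}$ and $r_-:=\pa_-r=-e^{\mathcal G-\beta}$. The curves $u=\text{const}$ are the outgoing rays, and the curves $v=\text{const}$ are the ingoing rays. The next lemma is proved as in \cite{AGS,CZ1}.

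\begin{lemma}\label{null}
The functions $\mathcal F,\mathcal G,\lambda$ are bounded, and $r\approx R$. Along outgoing and ingoing rays respectively,
\begin{equation}\label{flux}
d\beta\approx r(\bfe+\bfm)\,dv,\qquad-d\beta\approx r(\bfe-\bfm)\,du,
\end{equation}
and in both cases $|\omega|\le|d\beta|$.
\end{lemma}
\begin{proof}
We have $e_\pm\beta=\pm re^\beta(\bfe\pm\bfm)$ and $\omega(e_\pm)=re^\beta(\bfp\pm\bfm)$. So $\beta$ is monotone on each ray, and $|\omega|\le|d\beta|$ there by \eqref{ineq}. The relation $[\pa_+,\pa_-]=0$ gives $e_-\mathcal F=-\omega(e_-)$ and $e_+\mathcal G=\omega(e_+)$. Also $\mathcal F=\mathcal G=\beta$ at $t=0$, and $\mathcal F=\mathcal G$ on the axis. Integration bounds first $\mathcal F$ and then $\mathcal G$. The other assertions follow.
\end{proof}

Let $\Phi=\Psi_0\vartheta^0+\Psi_1\vartheta^1$, and put
\[
|\Phi|^2=|\Psi_0|^2+|\Psi_1|^2,\qquad\Phi_\pm=\Phi(\pa_\pm),\qquad\phi_\pm=r^{1/2}\Phi_\pm,\qquad D_\pm=\pa_\pm-2i\Im\Phi_\pm.
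\]
The divergence equation in \eqref{KK} and the $01$ component of the curl equation become
\begin{equation}\label{phi}
D_\mp\phi_\pm=-\frac{r_\pm}{2r}\phi_\mp+r^{1/2}S_\pm .
\end{equation}
Here $e^{-2\lambda}S_\pm$ are linear combinations of $\sigma$, $e^{-2\gamma}j_2$, $b_2^2$ and $\kappa b_2$ with constant coefficients. In particular $|S_\pm|\lesssim\bfs$.

\begin{lemma}\label{osc}
On an outgoing segment on which $r\ge r_1$ and $\beta\le\beta_1$, the oscillation of $|\phi_-|$ is $O((\beta_1/r_1)^{1/2})$. The same holds for $|\phi_+|$ on an ingoing segment. In particular $|\Phi_+|\lesssim1/r$.
\end{lemma}
\begin{proof}
The connection is unitary. By \eqref{phi}, the first oscillation is at most a constant times $\int(r^{-1}|\phi_+|+r^{1/2}\bfs)\,dv$. By \eqref{ineq} and \eqref{flux}, $\int(|\phi_+|^2+r\bfs)\,dv\lesssim\beta_1$, which gives the bound. The ingoing case is the same. For the last assertion follow the ingoing ray back to $t=0$.
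\end{proof}

\section{Estimates for fast particles}
We identify a geodesic with its projection to the orbit space. The two lemmas of this section also hold with the time orientation reversed, which exchanges $u$ with $-v$ and the indices $+$ with $-$.

\begin{lemma}\label{blue}
There is $c_1>0$ with the following property. Consider a future directed causal geodesic segment from $P$ to $Q$, with $r(P)>0$ and $u(Q)-u(P)\le c_1r(P)$. Let $\beta\le\beta_1$ on the null rectangle with vertices $P$ and $Q$. Then along the segment
\begin{equation}\label{blue1}
\Big|\int\omega\Big|+\int|\Psi_-|\,du\lesssim\beta_1^{1/2}.
\end{equation}
If $\xi_+(P)>0$, then $\xi_+\approx\xi_+(P)$ on the segment.
\end{lemma}
\begin{proof}
Write $r_P=r(P)$. For small $c_1$ we have $r\approx r_P+v-v(P)$ on the rectangle. By \eqref{flux},
\[
\iint|\Psi_+||\Psi_-|\,du\,dv\lesssim\Big(\iint\frac{|\phi_+|^2}{r^{1/2}}\Big)^{1/2}\Big(\iint\frac{|\phi_-|^2}{r^{3/2}}\Big)^{1/2}\lesssim\beta_1 .
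\]
Take two causal curves from $P$ to $Q$, one lying outside the other. By \eqref{GB} and \eqref{ineq},
\[
\int_{\text{outer}}\omega-\int_{\text{inner}}\omega=\iint_{\text{between}}\bfk\,d\mathrm{vol}_{\check g}\ge-C\beta_1 .
\]
Compare the segment with each of the two broken null paths which bound the rectangle. On these paths $\int|\omega|\le2\beta_1$. We obtain an upper and a lower bound, so $|\int\omega|\lesssim\beta_1$.

By Lemma \ref{osc}, $|\phi_-(u,v)|\le|\phi_-(u,v(P))|+C(\beta_1/r_P)^{1/2}$. Together with \eqref{flux} this gives the rest of \eqref{blue1}.

Finally $\dot u\approx\xi_-$, $\dot v\approx\xi_+$ and $M^2=\xi_+\xi_-$. So \eqref{geo} gives
\[
\Big|\frac{d}{ds}\log\xi_++\omega(\xi)\Big|\lesssim\frac{\dot u}r+\frac{\sqrt{\dot u\dot v}}r+|\Psi_-|\dot u .
\]
The right side has bounded integral, since $\int du\lesssim r_P$ and $\int r^{-2}dv\lesssim1/r_P$.
\end{proof}

\begin{lemma}\label{escape}
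There are small constants $c_0,\eta_0>0$ with the following property. Let $0<\eta\le\eta_0$, and let $\mu\le\eta\xi^0$ on a future directed causal geodesic segment. Suppose that $r>0$, $\xi^1>0$ and $|L|\le c_0r\xi^0$ at its initial point $P$. Then $\xi^1>0$ on the whole segment, and
\[
\Big|\log\frac{\xi^0}{\xi^0(P)}\Big|\le C+C\,\frac{\log(r/r(P))}{\log(1/\eta)},
\]
with $C$ independent of $\eta$.
\end{lemma}
\begin{proof}
Follow the segment as long as $\xi^1>0$, $u-u(P)\le c_1r_P$ and $r\le r_P/\eta$. There $\xi^0\approx\xi_+\approx\xi^0(P)$ by Lemma \ref{blue}. Hence \eqref{L} gives
\[
M/\xi^0\lesssim\eta+c_0r_P/r .
\]
For small $c_0,\eta_0$ it follows that $\xi^1\ge\xi^0/2$ and $du/dr\lesssim\eta^2+c_0^2r_P^2/r^2$. Therefore
\[
u-u(P)\le C(\eta+c_0^2)r_P\le\tfrac12c_1r_P .
\]
So the first two conditions persist until $r=r_P/\eta$. At that point $|L|\le C\eta c_0r\xi^0\le c_0r\xi^0$, and we can start again. Each stage multiplies $r$ by $1/\eta$ and changes $\xi^0$ by a bounded factor.
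\end{proof}

\begin{corr}\label{ingoing}
There is a function $\Theta$ such that, on the support of $f$, the inequality $\xi^0>\Theta$ implies
\[
|(\xi^1,\xi^2)|\ge\tfrac12\xi^0,\qquad\text{and}\qquad|\xi^2|\ge\tfrac12c_0\xi^0\ \text{ if }\ \xi^1<0 .
\]
\end{corr}
\begin{proof}
We have $\mu\le\Theta$. In view of \eqref{L}, it suffices to show that $\xi^1<0$ and $|L|\le c_0r\xi^0$ imply $\xi^0\le\Theta$. Fix $\eta$, and follow such a particle backwards from $(t,r)$ until either $\mu\ge\eta\xi^0$ or the initial slice is reached. By Lemma \ref{escape} the radius increases along the way, and it stays below $r_0+t$. At the endpoint $\xi^0\le C_\eps\eta^{-1}(1+(1+t)/r)^\eps$. Now apply the estimate of Lemma \ref{escape}, with $\eta$ so small that $C/\log(1/\eta)\le\eps$.
\end{proof}

\section{Non-concentration of energy}
\begin{theorem}\label{morrey}
There is $\delta\in(0,\frac18]$ such that $\beta(t,r)\le C_\eps(1+t)^\eps r^\delta$ for all $\eps>0$ and $0\le t<t_*$.
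\end{theorem}

\subsection{Setting}
Let $Q$ be the point at which we estimate $\beta$. By smoothness we may assume $t(Q)\ge\min(1,t_*/2)$. Subtract the same constant from $u$ and $v$ so that $Q=(-\ell,0)$. Fix a small $d>0$, independent of $Q$, such that
\[
\mathcal D=\{-d\le u\le-\ell,\ u\le v\le0\}
\]
lies in $\{t\ge0,\ r\le1\}$. Since $\ell\approx r(Q)$, we may assume $\ell<d$.

In this section $N\ge1$ denotes any number which is at most $C_\eps(1+t(Q))^\eps$ for every $\eps>0$. Implicit constants are independent of $\eps$ and of all sufficiently small $\delta$. Put
\[
E(\rho)=\beta|_{u=-\rho,\,v=0},\qquad s=\frac r{|u|}\lesssim1,\qquad\Lambda=1+|\log s| .
\]
The function $E$ is nondecreasing. Define
\[
\mathcal I[h]=\iint_{\mathcal D}h\,|u|^{-1-\delta}r\,du\,dv,\qquad I=\mathcal I[\bfe],\qquad J=\mathcal I[\Lambda^{-1/2}|\Phi|^2],
\]
\[
B=\ell^{-\delta}E(\ell)+\int_\ell^d\rho^{-\delta}dE(\rho).
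\]
Let $\mathcal D_\rho=\mathcal D\cap\{\rho\le|u|\le4\rho\}$, and extend $E$ by $E(d)$ for $\rho>d$. By \eqref{flux} and the definition of $B$, for $\rho\ge\ell$,
\begin{equation}\label{block}
\iint_{\mathcal D_\rho}\bfe\,r\,du\,dv\lesssim\rho E(4\rho),\qquad\int_\ell^d\rho'^{-1-\delta}E(\rho')\,d\rho'\lesssim I,\qquad\rho^{-\delta}E(\rho)\le B .
\end{equation}
Integrating by parts in $B$, we get
\begin{equation}\label{hole}
B\lesssim1+\delta I .
\end{equation}
We shall prove that, conversely, $I\lesssim B+N$.

Call $h$ \emph{negligible} if $\iint_{\mathcal D_\rho}|h|\,r\,du\,dv\le N\rho^{3/2}$ for all $\rho$. Then $\mathcal I[|h|]\le N$. Let $y=(v/u)^{1/4}\in[0,1]$. Since $y^{-3}$ is integrable in $v$, H\"older's inequality and \eqref{block} show that
\begin{equation}\label{negl}
y^{-1}\Theta\,(\bfe^{2/3}+r^{-4/3})\quad\text{is negligible.}
\end{equation}
By Lemma \ref{source} and Young's inequality, so are $y^{-1}(r\bfs)^2$, $\Theta\bfs$ and $\Theta r^{-1/3}|\Phi|$.

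\subsection{The waves away from the axis}
\begin{lemma}\label{step1}
For every $\eta>0$ we have $J\le\eta I+C_\eta(B+N)$.
\end{lemma}
\begin{proof}
Note that $1-y\approx s$. For $k\ge1$ let
\[
a_-=|u|^{-\delta}(1-y)^k,\qquad a_+=\frac{a_-}y,\qquad a_0=\frac{a_+}{(1-y)|u|}\approx\frac{a_+}r .
\]
We have $\pa_uy=y/(4|u|)$ and $\pa_vy=-1/(4y^3|u|)$. For $\delta\le\frac18$ this gives $\pa_ua_+\le-\frac18a_0$ and $\pa_va_-\ge\frac k4a_0$. By \eqref{phi},
\begin{multline*}
\pa_v(a_-|\phi_-|^2)-\pa_u(a_+|\phi_+|^2)\\
\ge a_0\Big(\tfrac18|\phi_+|^2+\tfrac k4|\phi_-|^2-C|\phi_+||\phi_-|-Cr^{3/2}\bfs\,(|\phi_+|+|\phi_-|)\Big).
\end{multline*}
Fix $k$ so large that the right side is at least $a_0(\frac1{16}(|\phi_+|^2+|\phi_-|^2)-Cr^3\bfs^2)$, and integrate over $\mathcal D$.

The boundary term on the axis vanishes, and the one on $u=-\ell$ has a favourable sign. The term on $v=0$ is $O(B)$ by \eqref{flux}. The term on $u=-d$ is $O(1)$, because $|\phi_+|^2\lesssim1/r$. Since $a_0\le y^{-1}|u|^{-1-\delta}$, we obtain
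\[
\mathcal I[s^{k-1}|\Phi|^2]\lesssim B+1+\mathcal I[y^{-1}(r\bfs)^2]\lesssim B+N .
\]
It remains to note that $\Lambda^{-1/2}\le\eta+C_\eta s^{k-1}$.
\end{proof}

\subsection{The kinetic energy and the matter}
\begin{lemma}\label{step2}
We have $\mathcal I[\Lambda^{1/2}(|\Psi_0|^2+\kappa^2+\varrho)]\lesssim J+B+N$.
\end{lemma}
\begin{proof}
Let $c_2>0$ be small. On the bounded range of $s$, choose a smooth function $n(s)$ with
\[
0<\inf n,\qquad n\le1,\qquad sn(s)\le c_2,\qquad n(s)=1-\frac1{2\log(1/s)}\ \text{ for small }s .
\]
Let $H>0$ solve $sH'=nH$. Then $H\approx s\Lambda^{1/2}$ and $1-n\lesssim\Lambda^{-1}$. Put $h=|u|^{-\delta}H(s)$. Since $du=e^{-\mathcal G}(\vartheta^0-\vartheta^1)$, \eqref{GB} gives
\[
-d(h\omega)=h\,\mathbf q\,\vartheta^0\wedge\vartheta^1,\qquad\mathbf q=\bfk+n\bfp-\zeta(\bfp+\bfm),\qquad\zeta=(\delta+n)se^{\beta-\mathcal G}.
\]
If $c_2$ and $\delta$ are small, then $0\le\zeta\le c_0^2/16$.

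The contribution of $\Phi$ to $\mathbf q$ is $(1+n)|\Psi_0|^2-(1-n)|\Psi_1|^2-\zeta|\Psi_+|^2$. That of $b_2$ is nonnegative, and that of $\kappa$ is at least $2\kappa^2$. The matter contributes
\[
\int\big((\xi^2)^2+n(\xi^1)^2+\zeta\xi^1\xi_-\big)\,d\nu .
\]
By Corollary \ref{ingoing}, the integrand is $\gtrsim(\xi^0)^2$ when $\xi^0>\Theta$, for either sign of $\xi^1$. The particles with $\xi^0\le\Theta$ contribute $O(\Theta^3)$ to this integral and to $\varrho$. Thus
\[
|\Psi_0|^2+\kappa^2+\varrho\le C\big(\mathbf q+C\Lambda^{-1}|\Phi|^2+\Theta\big).
\]
We now apply Stokes' theorem in $\mathcal D$. The function $h$ vanishes on the axis. On the three null sides $|h\omega|\lesssim|u|^{-\delta}|d\beta|$, so the boundary integral is $O(B+1)$. Since $h\approx\Lambda^{1/2}|u|^{-1-\delta}r$, the lemma follows.
\end{proof}

\subsection{The radial derivative}
\begin{lemma}\label{step3}
For every $\eta>0$ we have $\mathcal I[|\Psi_1|^2]\le\eta I+C_\eta(J+B+N)$.
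\end{lemma}
\begin{proof}
In the presence of matter there is no twist potential, but there is an approximate one. Define $Y$ by requiring $dY=e^{2\gamma}\Im\Phi$ along $r=1$ and along each line $t=\text{const}$. By \eqref{KK} and Lemma \ref{source},
\[
|d(e^{2\gamma}\Im\Phi)|\lesssim|j_2|+e^{2\gamma}|\kappa b_2|\lesssim\varrho^{2/3}+r^{-4/3}.
\]
The integral of the right side from $r$ to $1$ is $O(r^{-1/3})$, by H\"older's inequality. Hence $dY=e^{2\gamma}\Im\Phi+O(r^{-1/3})\,dt$.

Regard $U=(\gamma,Y)$ as a map into the plane with metric $d\gamma^2+e^{-4\gamma}dY^2$, which has curvature $-4$. Identify its tangent planes with $\mathbb C$ by means of $d\gamma+ie^{-2\gamma}dY$. The Levi-Civita connection is then $d-2ie^{-2\gamma}dY$. Thus the pullback connection is $D+O(\Theta r^{-1/3})$, and
\[
e_1U=\Psi_1,\qquad e_0U=\Psi_0+O(\Theta r^{-1/3}),\qquad D^a\Phi_a=O(\bfs).
\]

Let $\ell\le\rho\le d/8$. On $\mathcal D_\rho$, let $\fd$ be the distance from $U$ to its value at $(u,v)=(-4\rho,0)$. Integrate $dU$ along the outgoing ray up to $v=0$, and then along $v=0$. By \eqref{flux} and the Cauchy-Schwarz inequality,
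\begin{equation}\label{dist}
\fd\lesssim(E(4\rho)\Lambda)^{1/2}+N\rho^{1/2}.
\end{equation}
As a function on the target, $\frac12\fd^2$ has Hessian with eigenvalues $1$ and $2\fd\coth2\fd\in[1,1+2\fd]$. Let $\mathcal V_a$ be its differential at $U$, applied to $\Phi_a$. Then $|\mathcal V|\le\fd|\Phi|$, and
\[
\nabla^a\mathcal V_a\ge|\Psi_1|^2-C(1+\fd)\big(|\Psi_0|^2+\bfs+\Theta r^{-1/3}|\Phi|\big).
\]
Integrate this against a cutoff with gradient $O(1/\rho)$, which vanishes near the null sides of $\mathcal D_\rho$ and equals $1$ on
\[
\mathcal D'_\rho=\{\tfrac32\rho\le|u|\le3\rho,\ \tfrac12\le v/u\le1\}.
\]
With all integrals taken against $r\,du\,dv$, we obtain from \eqref{dist} and \eqref{negl}
\[
\iint_{\mathcal D'_\rho}|\Psi_1|^2\lesssim\iint_{\mathcal D_\rho}\Lambda^{1/2}|\Psi_0|^2+\frac{E(4\rho)^{1/2}}\rho\iint_{\mathcal D_\rho}\Lambda^{1/2}|\Phi|+N\rho^{3/2}.
\]
Since $\iint_{\mathcal D_\rho}\Lambda^{3/2}\lesssim\rho^3$, the middle term is at most
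\[
\eta\rho E(4\rho)+C_\eta\iint_{\mathcal D_\rho}\Lambda^{-1/2}|\Phi|^2 .
\]
Multiply by $\rho^{-1-\delta}$, sum over $\rho=2^i\ell\le d/8$, and use \eqref{block} and Lemma \ref{step2}. This gives the required bound on the union of the $\mathcal D'_\rho$.

Three parts of $\mathcal D$ remain. The part $v/u\le\frac12$, where $\Lambda\approx1$, contributes $O(J)$. The parts $|u|\approx\ell$ and $|u|\approx d$ contribute $O(B)$ by \eqref{block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morrey}]
Since $b_2^2\le\bfs$ is negligible, Lemmas \ref{step2} and \ref{step3} give $I\lesssim J+B+N$. Lemma \ref{step1} then gives $I\lesssim B+N$. These absorptions are allowed because $\mathcal D$ is a compact subset of the region where the solution is smooth. Insert the result into \eqref{hole} and fix $\delta$ small. We obtain $B\lesssim N$, and so $\beta(Q)=E(\ell)\lesssim N\ell^\delta$.
\end{proof}

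\section{Bounds on the momenta}
\begin{corr}\label{gamma}
We have $|\gamma|\lesssim\sqrt{\log(2+t)}$.
\end{corr}
\begin{proof}
For $r\ge r_1=(1+t)^{-1}$ use \eqref{gam}. For $r\le r_1$, Theorem \ref{morrey} with $\eps=\delta$ shows that the oscillation of $\gamma$ on $[r/2,r]$ is $O((r/r_1)^{\delta/2})$. Sum this over dyadic intervals.
\end{proof}

Close to the axis the field is therefore weak, and fast particles move along almost straight lines.

\begin{lemma}\label{cross}
There is $\eps_1>0$ with the following property. Let $\fe(r)=\eps_1(r/r_1)^{\delta/2}$, and suppose that $\beta\le\fe(r)^2$ for all $r$ and all $t\le t_1$. Then $\xi^0$ changes at most by a factor $2$ on any causal geodesic segment in $\{r\le r_1,\ t\le t_1\}$ on which $\mu\le\xi^0/10$.
\end{lemma}
\begin{proof}
By Proposition \ref{energy}, $|\alpha|+\beta+r(|b_2|+|\kappa|+|w|)\lesssim\fe$ for $r\le r_1$. Let $X=re^{i\theta}$ and $\Pi=(\xi^1+i\xi^2)e^{i\theta}$. These are the Cartesian position and momentum, and they are continuous across the axis. By \eqref{geo},
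\begin{equation}\label{vel}
dX/dt=\Pi/\xi^0+O(\fe).
\end{equation}

Consider first a short arc, meaning one whose duration is at most a fixed small multiple of $r$. Lemma \ref{blue} applies to it in both time directions. Let $\Omega=\int\omega$, taken from the beginning of the arc, so that $\Omega=O(\fe)$. Put
\[
\tilde\Pi=\big(\tfrac12(e^\Omega\xi_+-e^{-\Omega}\xi_-)+i\xi^2\big)e^{i\theta}=\Pi+O(\fe\xi^0).
\]
When we differentiate $\tilde\Pi$ using \eqref{geo}, the terms containing $\omega(\xi)$ cancel, and so do the Euclidean centrifugal terms. What remains is
\[
\Big|\frac{d\tilde\Pi}{ds}\Big|\lesssim\xi^0\Big(|\Psi_+|\dot v+|\Psi_-|\dot u+\frac\fe r\dot t\Big).
\]
By \eqref{blue1}, $\Pi$ changes by $O(\fe\sup\xi^0)$ on the short arc.

Let $\Pi_0$ be the initial value of $\Pi$. As long as $|\Pi-\Pi_0|\le|\Pi_0|/10$, \eqref{vel} shows that the component of $X$ along $\Pi_0$ increases at rate at least $\frac12$. So $r\ge\frac12|t-\bar t|$ for some $\bar t$. Divide the segment into short arcs, which accumulate at $\bar t$ if the axis is crossed. Since $\fe(r)/r$ is decreasing,
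\[
\frac{|\Pi-\Pi_0|}{|\Pi_0|}\lesssim\eps_1+\int\frac{\fe(r)}r\,dt\lesssim\eps_1+\int_0^{r_1}\frac{\fe(\rho)}\rho\,d\rho\lesssim\eps_1 .
\]
For small $\eps_1$ this improves the assumed bound, which therefore holds throughout.
\end{proof}

\begin{proposition}\label{momentum}
Along every causal geodesic, $\xi^0\le C_\eps(1+t)^\eps$ for $0\le t<t_*$ and all $\eps>0$. The constant is uniform for bounded initial values of $r$ and $\xi^0$.
\end{proposition}
\begin{proof}
Fix $t_1<t_*$ and $\eps<1$. Choose $\eta\le\min(\eta_0,\frac1{10})$ with $C/\log(1/\eta)\le\eps$, where $C$ is the constant of Lemma \ref{escape}. By Theorem \ref{morrey}, Lemma \ref{cross} applies with $r_1=C_\eps^{-1}(1+t_1)^{-\eps}$. By Corollary \ref{gamma}, we can choose $\Xi=C'_\eps(1+t_1)^\eps$ larger than each of
\[
\xi^0|_{t=0},\qquad\eta^{-1}\sup_{t\le t_1}\mu,\qquad|L|/(c_0r_1).
\]
If $\xi^0(t_1)>\Xi$, consider the segment from the last time at which $\xi^0=\Xi$ up to $t_1$.

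At its points with $r\ge r_1$ we have $\xi^1\ne0$ by \eqref{L}, and Lemma \ref{escape} applies in the time direction in which $r$ increases. Hence the segment has at most three parts: an ingoing part in $\{r\ge r_1\}$, a part in $\{r\le r_1\}$, and an outgoing part in $\{r\ge r_1\}$. Since $r\lesssim1+t_1$, Lemmas \ref{escape} and \ref{cross} give
\[
\xi^0(t_1)\lesssim\Xi\Big(1+\frac{1+t_1}{r_1}\Big)^{2\eps}\le C_\eps(1+t_1)^{5\eps}.\qedhere
\]
\end{proof}

\section{Pointwise estimates up to the axis}
In this section we suppose that $t_*<\infty$, and constants may depend on $t_*$. We work in the region $r+t\le r_0+2t_*$, which contains its own past and the supports of $f$ and $\Psi$. All estimates are clear for $t\le t_*/2$. At later times, the outgoing ray through a point with small $R$ starts on the axis. We write $\pa$ for either of $\pa_\pm$, and a subscript $\pm$ on $r$, $\lambda$ or $\psi$ denotes a derivative.

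\subsection{The equations in null coordinates}
By Section 6, $\gamma$ and the momentum support of $f$ are bounded. Let $\hat\xi^a$ be the components of $\xi$ in the frame $e^{-\lambda}\pa_T,e^{-\lambda}\pa_R,e_2$. A \emph{moment} is a function
\[
\langle h\rangle=\int h(\gamma,\lambda,\hat\xi^1,\hat\xi^2,q)\,f\,d\hat\xi^1d\hat\xi^2dq
\]
with $h$ smooth. We write $\mom$ when $h$ is irrelevant. Moments are bounded.

By \eqref{twist}, $b_2=O(r)$. Since $T_{02}=2b_0b_2+O(1)$, the energy bound then gives $\kappa=O(r)$. In particular $S_\pm$ is bounded. The equations of Section 2 take the form
\begin{equation}\label{nulleq}
\begin{aligned}
r_{+-}&=r\big(2e^{2\lambda}(b_2^2+\kappa^2)+\mom\big),\\
r_{\pm\pm}&=2\lambda_\pm r_\pm-r\big(2|\Phi_\pm|^2+\mom\big),\\
\lambda_{+-}&=-\Re\Phi_+\bar\Phi_--e^{2\lambda}(b_2^2+3\kappa^2)+\mom,\\
\pa_\pm b_2&=-(2\Re\Phi_\pm+r_\pm/r)b_2+\mom,\\
\pa_\pm\kappa&=-2r_\pm\kappa/r+cb_2\Im\Phi_\pm+\mom,\\
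S_\pm&=e^{2\lambda}(cb_2^2+c\kappa b_2)+\mom .
\end{aligned}
\end{equation}
On the axis $r_T=r_{TT}=0$. The first two equations then give $\lambda_R=0$, so $\lambda_+=\lambda_-$ and $\lambda_{++}=\lambda_{--}$ there. By \eqref{phi}, the curvature $\mathcal C=[D_+,D_-]$ is the sum of $c\Im(S_+-S_-)$ and an expression which is real bilinear in $(\Phi_+,\Phi_-)$.

The Vlasov equation expresses $\hat\xi_+\pa_+f+\hat\xi_-\pa_-f$ as a sum of terms $\Gamma h\,\pa_{\hat\xi}f$, where
\[
\Gamma\in\{r_\pm/r,\ \lambda_\pm,\ \Re\Phi_\pm,\ \Im\Phi_\pm,\ b_2,\ \kappa\}.
\]
Since the particles are massive, we may divide by $\hat\xi_\pm$. Integrating by parts in $\hat\xi$, we obtain a radial form of the Glassey-Strauss decomposition \cite{GS}:
\begin{equation}\label{GS}
\pa_\pm\langle h\rangle=\pa_\mp\mom+\sum_\Gamma\Gamma\mom .
\end{equation}

Finally, put $\psi=\log(r/R)$ and $\tP_\pm=e^{\psi/2}\Phi_\pm$. Then \eqref{phi} becomes
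\begin{equation}\label{flat}
(\mathcal L\tP)_\pm:=D_\mp\tP_\pm-\frac{\tP_+-\tP_-}{2R}=F_\pm,\qquad F_\pm=e^{\psi/2}S_\pm-\tfrac12\psi_\pm\tP_\mp .
\end{equation}

\begin{lemma}\label{apriori}
Let $a=\delta/2$. On any ingoing segment of $u$-length $\rho$ we have $\int|\Phi_-|\,du\lesssim\rho^a$. Moreover
\[
|\Phi_+|+|\lambda_+|+|\psi_+|+|\psi_-|+R|\psi_{++}|\lesssim R^{a-1}.
\]
\end{lemma}
\begin{proof}
If $R\ge\rho$ on the segment, then \eqref{flux} and Theorem \ref{morrey} bound the integral by $C(\rho/R)^{1/2}R^a\le C\rho^a$. A general segment is decomposed dyadically towards the axis. Integrating \eqref{phi} along ingoing rays now gives $|\phi_+|\lesssim R^{a-1/2}$. Integrating the equation for $\lambda_{+-}$ gives the bound on $\lambda_+$.

It follows that $|r_{++}|\lesssim R^{a-1}$, while $|r_{+-}|\lesssim R$. On an outgoing ray which leaves the axis with $r_+=k$, we therefore have $r_\pm=\pm k+O(R^a)$ and $r=kR+O(R^{1+a})$. The bounds on $\psi$ follow from
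\begin{equation}\label{psi}
\psi_\pm=\frac{r_\pm}r\mp\frac1R,\qquad\psi_{\pm\pm}=\frac{r_{\pm\pm}}r-\psi_\pm^2\mp\frac{2\psi_\pm}R .\qedhere
\end{equation}
\end{proof}

\subsection{A linear estimate}
Let $\ell>0$ be small, $t_0=t_*-\ell$ and $t_0<t_1<t_*$.

\begin{lemma}\label{linear}
Let $W_\pm$ and $X'$ be smooth up to the axis on the part $t\le t_1$ of the orbit space, and vanish for $t\le t_0$ and for $r\ge r_0+t$. Suppose that
\[
\mathcal LW=X,\qquad D_+X_+=D_-X'+X'',\qquad|X_\pm|+|X'|+R|X''|\le\fm(R),
\]
where $\fm$ is nonincreasing and $R\fm(R)$ is nondecreasing. If $\ell$ is small enough, then
\[
\sup|W|\le C\|\fm\|_*,\qquad\|\fm\|_*:=\int_0^\ell\fm(R)\log\frac1R\,dR .
\]
The constant $C$ and the threshold for $\ell$ depend only on the data and $t_*$.
\end{lemma}
\begin{proof}
\emph{Step 1: the gauge.} Multiply all the complex unknowns by a common phase, so that $D_+=\pa_+$ and $D_-=\pa_--i\varpi$, with $\varpi=0$ at $t=t_1$. Then
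\[
|\pa_+\varpi|=|\mathcal C|\lesssim1+R^{a-1}|\Phi_-| .
\]
Take an ingoing segment of length $\rho$ on which $R\ge\rho$, and integrate over the strip of outgoing rays from it to $t=t_1$. Lemma \ref{apriori} gives $\int|\varpi|\,du\lesssim\rho^a$. A dyadic decomposition removes the condition $R\ge\rho$. So $\fg=1+|\Phi_-|+|\varpi|$ satisfies
\begin{equation}\label{g}
|\mathcal C|\lesssim\fg/R,\qquad\int\fg\,du\lesssim\rho^a\ \text{ on ingoing segments of length }\rho .
\end{equation}

\emph{Step 2: removal of the source.} Solve
\[
D_-Y_++\frac2RY_+=X_+,\qquad D_+Y_-+\frac1{2R}Y_-=X_-,
\]
with $Y_\pm=0$ for $t\le t_0$ and $Y_-=0$ on the axis. The integrating factors are $R^{-2}$ and $R^{1/2}$, and the rays have length $O(\ell)$. The monotonicity assumptions on $\fm$ give
\[
|Y_\pm|\lesssim\min(R,\ell)\,\fm(R)\lesssim\|\fm\|_*,\qquad|D_\mp Y_\pm|\lesssim\fm .
\]
The function $Y'=D_+Y_+-X'$ satisfies
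\[
D_-Y'+\frac2RY'=X''-\frac{2X'}R+\frac{2Y_+}{R^2}-\mathcal CY_+=O\Big(\frac\fm R+\fm\fg\Big).
\]
By \eqref{g}, $|Y'|\lesssim\fm$, and so $|D_+Y_+|\lesssim\fm$.

Put $V=W-Y$. Then $\mathcal LV=\tilde X$, where
\[
\tilde X_+=\frac{5Y_+-Y_-}{2R},\qquad\tilde X_-=\frac{Y_+}{2R}.
\]
Since $Y_-$ does not occur in $\tilde X_-$, we have $|D_+\tilde X_+|+|D_-\tilde X_-|+|\tilde X|/R\lesssim\fm/R$.

Let $\mathcal N=\sup|V|+\|\fm\|_*$. We claim that
\begin{equation}\label{DV}
|D_+V_\pm|\lesssim\mathcal N/R .
\end{equation}
For $V_-$ this is the equation. For $V_+$ we differentiate the equation and find
\[
|D_-(R^{1/2}D_+V_+)|\lesssim\mathcal NR^{-3/2}+(\fm+\mathcal N\fg)R^{-1/2}.
\]
Integration along the ingoing ray gives \eqref{DV}.

\emph{Step 3: the wave equation.} Let $V_0=\frac12(V_++V_-)$ and $V_1=\frac12(V_+-V_-)$, and define $\tilde X_1$ in the same way. The system $\mathcal LV=\tilde X$ implies
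\begin{align*}
(D_T^2-D_R^2-R^{-1}D_R)V_0&=\tfrac12(D_+\tilde X_++D_-\tilde X_-)+\tilde X_1/R+O(|\mathcal C||V|),\\
(D_T^2-D_R^2-R^{-1}D_R+R^{-2})V_1&=\tfrac12(D_+\tilde X_+-D_-\tilde X_-)+O(|\mathcal C||V|).
\end{align*}
In our gauge $D_T^2-D_R^2=\pa_-\pa_+-i\varpi\pa_++\frac12\mathcal C$. Regard $(T,R,\theta)$ as polar coordinates on 2+1 dimensional Minkowski space, with wave operator $\Box$. By \eqref{g} and \eqref{DV},
\begin{equation}\label{box}
|\Box V_0|+|\Box(V_1e^{i\theta})|\lesssim\frac\fm R+\frac{\mathcal N\fg}R\qquad(R>0).
\end{equation}
Both functions are bounded, so there is no distributional source on the axis. Indeed, the Laplacian of a cutoff of the form $\chi(\log R/\log\eps)$ tends to zero in $L^1(\R^2)$ as $\eps\to0$.

We may therefore represent both functions using the retarded fundamental solution $\frac1{2\pi}(T^2-|x|^2)_+^{-1/2}$. Its integral over a time $O(\ell)$ is $O(\log(1/|x|))$ and is supported in $|x|\lesssim\ell$. By rearrangement, the term $\fm/R$ in \eqref{box} contributes $O(\|\fm\|_*)$.

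For the other term we use the elementary inequality
\[
\int_0^{2\pi}(A_1+A_2\cos\theta)_+^{-1/2}d\theta\lesssim|A_1-A_2|^{-1/2}\qquad(A_2\ge0),
\]
together with $(T-T')^2-(R+R')^2=(u-v')(v-u')$. The contribution at $(u,v)$ is at most
\[
C\mathcal N\iint\frac{\fg(u',v')\,du'dv'}{|u-v'|^{1/2}(v-u')^{1/2}},
\]
where we integrate over the past of $(u,v)$ in $\{t\ge t_0\}$. For fixed $v'$ we have $u'\le u'':=\min(u,v')$ and $v-u'\ge|u-v'|+(u''-u')$. By \eqref{g} and a dyadic decomposition, $\int\fg\,(v-u')^{-1/2}du'\lesssim|u-v'|^{a-1/2}$. The double integral is thus $O(\ell^a)$.

We have shown that $\mathcal N\lesssim\|\fm\|_*+\ell^a\mathcal N$, which proves the lemma.
\end{proof}

Below, $\chi(t)$ is a cutoff which vanishes for $t\le t_0$ and equals $1$ for $t\ge t_0+\ell/2$. We write $C(\ell)$ for constants which depend on $\chi$ and on the smooth solution for $t\le t_0+\ell/2$. No constant depends on $t_1$. Suprema are taken over $t\le t_1$.

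\subsection{Bounds on the first derivatives of the metric}
\begin{proposition}\label{C0}
The functions $\Phi_\pm$, $\lambda_\pm$, $\pa^2r$ and $\psi_\pm$ are bounded for $t<t_*$.
\end{proposition}
\begin{proof}
Let $K_0=1+\sup|\Phi|$. Integrate the equation for $\lambda_{+-}$, first along ingoing and then along outgoing rays. Lemma \ref{apriori} gives $|\lambda_\pm|\lesssim K_0$. Thus $|\Gamma|\lesssim R^{-1}+K_0$. By \eqref{nulleq} and \eqref{GS},
\[
D_+(e^{\psi/2}S_+)=D_-(e^{\psi/2}\mom)+O(R^{-1}+K_0).
\]
By Lemma \ref{apriori} and \eqref{flat},
\[
|F_\pm|\lesssim K_0R^{a-1},\qquad|D_+\tP_-|\lesssim K_0/R,\qquad|D_+(\psi_+\tP_-)|\lesssim K_0R^{a-2}.
\]
So Lemma \ref{linear} applies to $\chi\tP$ with $\fm=C(\ell)+CK_0R^{a-1}$. It gives
\[
K_0\le C(\ell)+CK_0\,\ell^a\log(1/\ell).
\]
Choosing $\ell$ small, we bound $K_0$. Then \eqref{nulleq} bounds $\pa^2r$. Near the axis
\begin{equation}\label{avg}
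e^{\psi(u,v)}=\int_0^1r_+(u,u+\tau(v-u))\,d\tau,
\end{equation}
which bounds $\psi_\pm$.
\end{proof}

\subsection{A logarithmic bound on the second derivatives}
The Cartesian frame
\[
E_0=e_0,\qquad E_1=\cos\theta\,e_1-\sin\theta\,e_2,\qquad E_2=\sin\theta\,e_1+\cos\theta\,e_2
\]
is smooth across the axis. Regard $f$ as a function of $t$, $x$, $q$ and the spatial components of $\xi$ in this frame. Let $Z(t_1)$ be $3$ plus the supremum of its first derivatives over $t\le t_1$.

The frames $(e_0,e_1)$ and $(e^{-\lambda}\pa_T,e^{-\lambda}\pa_R)$ differ by a boost of rapidity $\frac12\log|r_+/r_-|$, which has bounded derivatives. Hence every moment satisfies $|\pa\mom|\lesssim Z$.

\begin{proposition}\label{C1}
For $t\le t_1<t_*$ we have $|\pa\Phi_\pm|\lesssim\log^2Z(t_1)$.
\end{proposition}
\begin{proof}
Put
\[
K=1+\sup(|\pa\Phi_+|+|\pa\Phi_-|),\qquad K_1=K+\log Z,\qquad P=K+Z .
\]
\emph{Step 1: the coefficients.} The sum $\sum\Gamma\mom$ in \eqref{GS} is $O(1/R)$. It is also $O(Z)$, being a difference of derivatives of moments. So \eqref{nulleq} gives
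\[
\pa_\mp(\lambda_{\pm\pm}-\mom)=O\big(K+\min(R^{-1},Z)\big).
\]
Integrating along ingoing and then outgoing rays, we get $|\pa^2\lambda|\lesssim K_1$. Then $|\pa^3r|\lesssim P$ by \eqref{nulleq}. Differentiating \eqref{avg} and the first identity in \eqref{psi}, we find $|\pa^2\psi|\lesssim\min(R^{-1},P)$.

Let $\mathcal A$ be the class of smooth functions $h$ with
\[
|h|\lesssim1,\qquad|\pa h|\lesssim\min(R^{-1},P)+K_1 .
\]
It is closed under products. It contains $R$, $r_\pm$, $\lambda_\pm$, $\psi_\pm$, $b_2$, $\kappa$, the real and imaginary parts of $\Phi_\pm$, and smooth functions of $\gamma,\lambda,\psi$. In particular $R\Gamma\in\mathcal A$. Let $\mathcal M$ be the class of finite sums of terms $h$ and $h\mom$ with $h\in\mathcal A$. For $Y\in\mathcal M$ we have $|Y|\lesssim1$ and $|\pa Y|\lesssim P$. By \eqref{GS},
\begin{equation}\label{M}
D_+Y=D_-Y'+O(R^{-1}+K_1),\qquad Y'\in\mathcal M,
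\end{equation}
and both terms on the right vanish outside the supports of the coefficients $h$.

\emph{Step 2: one derivative of the source.} We claim that
\begin{equation}\label{DF}
D_TF_\pm=D_\mp F'_\pm+R^{-1}F''_\pm,\qquad F'_\pm,F''_\pm\in\mathcal M .
\end{equation}
Since $F_\pm\in\mathcal M$ and $2D_T=D_++D_-$, it suffices to decompose $D_\pm F_\pm$. For the moment in $S_\pm$ we use \eqref{GS}. The derivatives of $b_2$ and $\kappa$ lie in $R^{-1}\mathcal M$ by \eqref{nulleq}. So does $D_\pm(\psi_\pm\tP_\mp)$, by \eqref{psi}, \eqref{nulleq} and \eqref{flat}. This proves \eqref{DF}.

\emph{Step 3: the corrected derivative.} Let $\zeta$ be a cutoff in the variable $PR$, with $\zeta=0$ for $R\le1/P$ and $\zeta=1$ for $R\ge2/P$. Then $\zeta$ and $R\pa\zeta$ belong to $\mathcal A$. Put $W=D_T\tP-\zeta F'$. By \eqref{flat} and \eqref{DF},
\[
(\mathcal LW)_\pm=(1-\zeta)D_TF_\pm+\frac1R\Big(\zeta F''_\pm-R(\pa_\mp\zeta)F'_\pm+\tfrac12\zeta(F'_+-F'_-)\Big)\mp\tfrac12\mathcal C\tP_\pm .
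\]
The expression in large parentheses belongs to $\mathcal M$, with coefficients supported in $R\ge1/P$. The last term belongs to $\mathcal M$. By \eqref{M}, these two terms satisfy the hypothesis on $X$ in Lemma \ref{linear}, with $\fm$ a multiple of $\min(R^{-1},P)+K_1$.

The first term is $O(P)$ and is supported in $R\le2/P$. Differentiating \eqref{DF}, we get
\[
D_+D_TF_+=2D_T^2F_+-D_-D_TF_+=D_-(2D_TF'_+-D_TF_+)+O(P/R).
\]
So this term satisfies the same hypothesis. Multiplication of $W$ by $\chi$ adds only $C(\ell)$ to $\fm$, because $|\pa\zeta|\lesssim1/R$. Lemma \ref{linear} now gives
\begin{equation}\label{DT}
\sup|D_T\tP|\le C(\ell)+C\log^2P+CK_1\,\ell\log(1/\ell).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{flat},
\[
D_+\big(R(\tP_+-\tP_-)\big)=R\,(2D_T\tP_+-F_+-F_-).
\]
Integrating from the axis, we get $|\tP_+-\tP_-|\lesssim R(1+\sup|D_T\tP|)$. Then \eqref{flat} bounds $D_\mp\tP_\pm$, and so $K\lesssim1+\sup|D_T\tP|$. For small $\ell$, \eqref{DT} gives $K\lesssim\log^2(K+Z)$. Hence $K\lesssim\log^2Z$.
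\end{proof}

\section{Global regularity and completeness}
\subsection{The derivatives of the distribution function}
We still suppose that $t_*<\infty$. With $x^\perp=(-x_2,x_1)$, the Cartesian frame is
\[
E_0=e^{-\alpha}(\pa_t-wx^\perp\cdot\nabla),\qquad E_i=\pa_i-\frac{1-e^{-\beta}}{r^2}\,x_i\,x\cdot\nabla .
\]
Compute the commutators of these fields and use \eqref{Ein}. One finds that their coefficients and their connection coefficients are smooth functions of $x$ and of
\begin{equation}\label{list}
\alpha,\quad\beta,\quad w,\quad\frac{1-e^{-2\beta}}{r^2},\quad\bfp\,x,\quad\frac{\bfm\,x}r,\quad\frac{\kappa\,x}{r^2}.
\end{equation}
All of these are bounded, by Proposition \ref{C0}. As in \cite{An,Fj}, we control the derivatives of $f$ through the Jacobi equation.

\begin{proposition}\label{Z}
The function $Z$ and the components of $\nabla\Psi$ are bounded for $t<t_*$.
\end{proposition}
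\begin{proof}
Let $k(t)=\log Z(t)$. Recall that $b_2=O(r)$, $\pa b_2=O(1)$, and $\Psi_1$ vanishes on the axis. So Proposition \ref{C1} gives $|\nabla\Psi|\lesssim k^2$. The curvature of $g$ is bounded, since in three dimensions it is determined by $T_{ab}$.

Consider the orthonormal frame $e^\gamma(E_a-A(E_a)\pa_z)$, $e^{-\gamma}\pa_z$ of ${}^{(4)}g$. Its connection coefficients are bounded. By the Kaluza-Klein formulas, the components of the curvature of ${}^{(4)}g$ are $e^{2\gamma}$ times expressions linear in $\mathrm{Riem}(g)$ and $\nabla\Psi$ and quadratic in $\Psi$. They are therefore $O(k^2)$.

Along the trajectory of a particle, proper time is comparable with $t$. The frame components of a Jacobi field $\mathcal J$ and of its covariant derivative $\mathcal J'$ satisfy
\[
\Big|\frac{d\mathcal J}{dt}\Big|\lesssim|\mathcal J|+|\mathcal J'|,\qquad\Big|\frac{d\mathcal J'}{dt}\Big|\lesssim k^2|\mathcal J|+|\mathcal J'| .
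\]
Since $k$ is nondecreasing, $y=k|\mathcal J|+|\mathcal J'|$ satisfies $dy/dt\ge-Cky$.

A first derivative of $f$ at time $t$ corresponds to a Jacobi field with $y(t)\lesssim k(t)$. Since $f$ is constant along geodesics, this derivative is $O(y(0))$. Thus
\[
Z(t)\lesssim k(t)\exp\Big(C\int_0^tk\Big).
\]
It follows that $k(t)\lesssim1+\int_0^tk$, and Gronwall's inequality bounds $k$.
\end{proof}

\subsection{Higher derivatives}
\begin{proposition}\label{global}
We have $t_*=\infty$.
\end{proposition}
\begin{proof}
Suppose that $t_*<\infty$, and let $\mathcal B$ be the disc $|x|\le r_0+t_*+1$. Use components in the Cartesian frame, and put
\[
N_k(t)=1+\|\Psi(t)\|_{H^k(\R^2)}+\|f(t)\|_{H^k(\R^5)} .
\]
By Proposition \ref{Z}, $\Psi$ and $f$ are bounded in $W^{1,\infty}$. We claim that $\gamma$ and the quantities \eqref{list} are bounded in $W^{1,\infty}(\mathcal B)$, and are $O(N_k)$ in $H^k(\mathcal B)$.

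The radial and angular parts of a rotation equivariant vector field on $\mathcal B$ are its even and odd parts under a reflection. So these projections are bounded in every Sobolev norm. Applied to the Cartesian vector fields $T(E_0,E_i)$ and $T(E_i,E_j)x^j$, they control $\bfm x/r$, $T_{02}x/r$ and $T_{11}x$. The field equations give
\[
\frac{\kappa x}{r^2}=c\int_0^1\tau^2\Big(e^\beta T_{02}\frac xr\Big)(\tau x)\,d\tau,\qquad\frac{1-e^{-2\beta}}{r^2}=2\int_0^1\tau\,\bfe(\tau x)\,d\tau,
\]
\[
\nabla\beta=e^{2\beta}\bfe\,x,\qquad\nabla\alpha=e^{2\beta}\bfp\,x,\qquad\nabla w=2e^{\alpha+\beta}\frac{\kappa x}{r^2},\qquad E_i\gamma=\Re\Psi(E_i).
\]
The two averaging operators are bounded on $W^{1,\infty}(\mathcal B)$ and $H^k(\mathcal B)$. The second line shows that $\alpha,\beta,w,\gamma$ are Lipschitz, and the claimed $W^{1,\infty}$ bounds follow. If the claim holds in $H^{k-1}$, the second line bounds $\alpha,\beta,w,\gamma$ in $H^k$. The Moser inequalities \cite[Chapter 13]{Ta} then bound the other quantities in $H^k$. This proves the claim by induction.

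By \eqref{KK}, the Cartesian components of $\Psi$ solve a symmetric hyperbolic system with principal parts $E_0\Psi_0-\sum_iE_i\Psi_i$ and $E_0\Psi_i-E_i\Psi_0$. Its lower order terms are smooth functions of $x$, $\Psi$, $\gamma$ and \eqref{list}, together with momentum integrals of $f$. The function $f$ solves a transport equation. Its coefficients are smooth functions of the same quantities and of the momenta, which range over a fixed compact set. We use the commutator estimate
\[
\|[\pa^k,h_1]\pa h_2\|_{L^2}\lesssim\|\pa h_1\|_{L^\infty}\|h_2\|_{H^k}+\|h_1\|_{H^k}\|\pa h_2\|_{L^\infty}.
\]
The $L^2$ energy estimates for the two equations then give $dN_k/dt\le C_kN_k$.

Thus all spatial derivatives are bounded. The evolution equations and the formulas above bound the time derivatives, by induction on their order. After a shift of $z$ we have $A(\pa_t)=0$, so that $\pa_tA=dA(\pa_t,\cdot)$ is controlled as well. Outside $\mathcal B$ the solution is \eqref{ext}. Hence the solution extends smoothly to $t=t_*$, and it induces admissible data there. Theorem \ref{local} and Lemma \ref{gauge} continue it beyond $t_*$, a contradiction.
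\end{proof}

\subsection{Completeness}
\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{global} and time reversal, the solution exists on $\R\times\R^3$. Causal curves satisfy $|dr/dt|\le1$, and so have bounded coordinate speed on bounded time intervals. Hence the slices $t=\text{const}$ are Cauchy surfaces. The stated estimates are Theorem \ref{morrey}, Corollary \ref{gamma} and Proposition \ref{momentum}, since the energy of a particle is $e^\gamma\xi^0$.

On an inextendible causal geodesic, $t$ takes all real values. By Corollary \ref{gamma} and Proposition \ref{momentum}, the affine parameter satisfies
\[
\frac{d\tau}{dt}=\frac{e^{\alpha-2\gamma}}{\xi^0}\gtrsim(1+|t|)^{-1/2},
\]
with a constant depending on the geodesic. So $\tau$ is unbounded in both directions. The development is thus causally geodesically complete. In particular it has no proper extension, and it is the maximal development.
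\end{proof}

\end{document}
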